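\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\OPT}{OPT}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\gap}{gap}

\begin{document}

\title[Wasserstein distances in almost linear time]{Persistence Diagrams, Signed Measures, and Planar Optimal Transport in Almost Linear Time}
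\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Wasserstein distance between two persistence diagrams with $n$ points is the value of a linear program with order $n^2$ variables. We show that it can be computed to $L$ bits in expected time $n^{1+o(1)}L^{O(1)}$, where $L$ also bounds the length of the input numbers. This holds for $W_p$ with every rational $p\geq1$ when the plane has the $\ell^\infty$ or $\ell^1$ norm, and for $W_1$ and $W_2$ when it has the Euclidean norm. Multiplicities are arbitrary, and for $W_1$ they may be negative. The result includes planar optimal transport and Euclidean bipartite matching. In particular, an exactly optimal transport plan for the quadratic cost in the plane can be found in almost linear time. To our knowledge, the best previous exponent for these Euclidean problems at this precision was $3/2$ for unit masses and $2$ in general. The main tool is that a nonnegative matrix of rank four agrees, up to a constant factor, with the distances in a directed graph of almost linear size. We also obtain bounds in every fixed dimension.
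\end{abstract}

\maketitle

\section{Introduction}

Persistent homology summarizes data by a \emph{persistence diagram}, a finite multiset of points in a half plane. Diagrams are compared using the \emph{Wasserstein distances} $W_p$, which are transport distances in which the diagonal may emit or absorb mass \cite{CSEHM,DL}. Bubenik and Elchesen \cite{BE} developed these distances for a general metric pair $(X,A)$. They extended $W_1$ to \emph{virtual persistence diagrams}, whose multiplicities may be negative, and then to a norm on a vector space $V(X,A)$. Signed measures of this kind arise in multiparameter persistence, where they are compared using such norms \cite{LSCBO}.

One stated purpose of the framework of \cite{BE} is to support new algorithms. Its distances and its norm are the values of linear programs with a variable for each pair of points, so the first algorithmic question is whether they can be evaluated in about the time needed to read the input. For Euclidean transport in the plane, the search for fast algorithms goes back to Vaidya \cite{Vai}, and there has been a choice between speed and accuracy. Near linear algorithms exist for $W_1$, but their running time is polynomial in the inverse of the error. Algorithms that are exact, or whose running time is polynomial in the number of correct digits, take time about $n^{3/2}$ for unit masses and about $n^2$ for general masses.

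The main goal of this paper is to obtain almost linear time and high precision together.

\subsection{Our contributions}

Let $\alpha$ and $\beta$ be diagrams supported on a total of $n$ points, with integer coordinates of absolute value at most $M$ and total multiplicity $U$. Let $0<\eps<1$ and put
\begin{equation}\label{eq:L}
 L=\lceil\log_2(2MU/\eps)\rceil .
\end{equation}
The cost of a matching is the sum of the $p$th powers of the matched distances, so the optimal cost is $W_p(\alpha,\beta)^p$.

\subsubsection{Persistence diagrams and transport in the plane}

\begin{theorem}\label{thm:intro}
Let $A\subset\R^2$ be the diagonal or the empty set. If $A$ is empty, assume that $\alpha$ and $\beta$ have equal mass. Suppose that
\begin{enumerate}[(i)]
\item the plane has the $\ell^\infty$ or $\ell^1$ norm and $p\geq1$ is a fixed rational number, or
\item the plane has the Euclidean norm and $p\in\{1,2\}$.
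\end{enumerate}
There is a Las Vegas algorithm that finds, in expected time $n^{1+o(1)}L^{O(1)}$, a matching of cost at most $W_p(\alpha,\beta)^p+\eps$ and a dual solution certifying this bound. If $p$ is an integer in \textup{(i)}, or $p=2$ in \textup{(ii)}, then it finds an optimal matching.
\end{theorem}

The exponent of $n$ is optimal. With $A=\emptyset$, case (ii) is the planar transportation problem with linear or quadratic cost, and it contains Euclidean bipartite matching.

\subsubsection{Virtual persistence diagrams and the Wasserstein norm}
The same bound holds for $W_1$ between virtual persistence diagrams and for the norm on $V(X,A)$. The algorithm also returns a $1$-Lipschitz function that vanishes on $A$ and attains the norm to within $\eps$ (Corollary~\ref{cor:norm}).

\subsubsection{Metric pairs in higher dimensions}
For polyhedral norms, the almost linear bound holds for every rational $p\geq 1$ in every fixed dimension $d$. For the Euclidean $W_2$ we obtain the exponent $2-2/(\lceil d/2\rceil+1)$, which is the exponent known for finding a single bichromatic closest pair \cite{AESW}. In $\R^3$ both Euclidean distances $W_1$ and $W_2$ have exponent $4/3$ (Theorem~\ref{thm:main}).

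\subsubsection{Networks for nonnegative matrices}
Consider a nonnegative $N\times N$ matrix given by a factorization of rank four. We construct a directed graph with $N^{1+o(1)}L^{O(1)}$ edges whose distances agree with the entries up to a factor of $4$ (Theorem~\ref{thm:rank}). We prove similar statements for nonnegative Monge matrices and for the reduced costs of the Euclidean distance in the plane (Propositions~\ref{prop:monge} and~\ref{prop:euclid}).

\subsection{Remarks on our algorithm}

We do not compress the cost matrix $c$. We maintain a feasible dual solution $(u,v)$ and compress the \emph{slack matrix} $c_{ij}-u_i-v_j$. It suffices to do this up to a constant factor, because one minimum cost flow in the compressed graph then removes a constant fraction of the dual gap. Dual feasibility says that the slack matrix is nonnegative, and this is what makes compression possible. For the quadratic cost in the plane, the entries are the values of affine functions at points of $\R^3$, and all of the points lie in the polyhedron on which all of the functions are nonnegative. Polyhedra in $\R^3$ have linear complexity.

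The result has three limitations. The running time depends on $L$, so the algorithm is not strongly polynomial. For the Euclidean $W_1$, whose values are sums of square roots, we obtain any prescribed precision but do not decide exact optimality. We do not treat the Euclidean norm with $p\notin\{1,2\}$. In addition, the algorithm calls the flow algorithm of \cite{CKL}, and we make no claim about its speed in practice.

\subsection{Related work}

Vaidya \cite{Vai} solved planar Euclidean bipartite matching in time $O(n^{5/2}\log n)$. This was improved to nearly quadratic time in \cite{AES,KMRSS}, and nearly quadratic time was reached for general masses in \cite{AFPVX}. For unit masses, scaling algorithms give high precision, or exact solutions for integer points, with exponent $3/2$ \cite{SA,Sha}. Subquadratic exact algorithms for random inputs are given in \cite{GRS}. For $p=1$ there are near linear approximation schemes with polynomial dependence on $1/\eps$ \cite{KNP,FL}. For $p=2$ and unit masses, the fastest approximation scheme that we know has exponent $5/4$ \cite{LR}. Algorithms designed for persistence diagrams include \cite{KMN,DZ}. Embedding into $L^1$ cannot give even a constant factor approximation \cite{NS,GORY}.

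The work closest in method is that of Cabello, Cheng, Cheong and Knauer \cite{CCCK}. They combine almost linear time flows with the compression of graphs by complete bipartite subgraphs \cite{FM}, and compute the bottleneck distance $W_\infty$ for the $\ell^\infty$ norm in almost linear time. For polyhedral norms and $p=1$, range trees similarly represent the cost matrix exactly, and we claim no novelty in that case.

Several of our ingredients are classical. Iterating on reduced costs is the basis of scaling algorithms \cite{GT}, and approximate flow solvers are boosted by residual iteration in \cite{She}. The sampling argument of Section~\ref{sec:rank} follows Clarkson \cite{Cla} and the shallow cuttings of Matou\v{s}ek \cite{Mat92}. The resulting covers are of the type that Erickson used to study halfspace emptiness \cite{Eri}. The passage from nested polytopes to nonnegative factorizations comes from the theory of extended formulations \cite{Yan}, and routing through portals on a line comes from \cite{Aro}. What is new here is that these covers give sparse graphs approximating slack matrices multiplicatively, and the use of those graphs to solve the transportation problem.

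\subsection{Organization of the paper}

Section~\ref{sec:background} fixes notation and states the results that we quote. Section~\ref{sec:networks} reduces the transportation problem to the construction of sparse networks for slack matrices. We construct such networks for matrices of low rank in Section~\ref{sec:rank}, for Monge matrices in Section~\ref{sec:monge}, and for the Euclidean distance in Section~\ref{sec:euclid}. Section~\ref{sec:main} proves the main theorem.

\section{Background and notation}\label{sec:background}

\subsection{Persistence diagrams and Wasserstein distances}

Let $X=\R^d$ with $d\geq2$. The norm on $X$ is either the Euclidean norm $|\cdot|$ or \emph{polyhedral}, which means that $\norm{x}=\max_{e\in E}\ip{e}{x}$ for a finite set $E\subset\Q^d$. Let $A\subset X$ be a finite union of closed rational polyhedra, possibly empty. Classical persistence diagrams correspond to $d=2$ with $A$ the diagonal.

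Following \cite{BE}, a \emph{persistence diagram} on $(X,A)$ is a finite formal sum of points of $X$, taken modulo points of $A$. We write
\[
 \alpha=\sum_{i\in I}a_ix_i,\qquad \beta=\sum_{j\in J}b_jy_j,
\]
where the $x_i$ are distinct, the $y_j$ are distinct, none of them lies in $A$, and the multiplicities are positive integers. Put $|\alpha|=\sum_i a_i$ and $|\beta|=\sum_j b_j$. If $A=\emptyset$, we assume that $|\alpha|=|\beta|$.

A \emph{matching} is a formal sum of pairs $(x,y)$ whose marginals are $\alpha$ and $\beta$ modulo points of $A$. Its cost is the sum of $\norm{x-y}^p$ over its terms, and $W_p(\alpha,\beta)^p$ is the least such cost. For $A\neq\emptyset$, let $V(X,A)$ be the space of finite real linear combinations of points of $X$ modulo points of $A$. If $\mu=\mu^+-\mu^-$ has integer coefficients, then its Wasserstein norm is $\norm{\mu}_{W_1}=W_1(\mu^+,\mu^-)$. The distance between two virtual persistence diagrams is the norm of their difference \cite[Sections 4 and 7]{BE}.

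\subsection{The transportation problem}\label{sec:transport}

Consider nonnegative integer supplies $a_i$ and demands $b_j$ with equal sums, and a matrix $c$. A \emph{plan} is a nonnegative matrix $\sigma$ with row sums $a_i$ and column sums $b_j$. Let $\OPT(c)$ be the minimum of $\sum\sigma_{ij}c_{ij}$ over all plans. It is attained by an integer plan. \emph{Potentials} $(u,v)$ are \emph{feasible} if their \emph{slack matrix}
\[
 r_{ij}=c_{ij}-u_i-v_j
\]
is nonnegative. Their value is $\val(u,v)=\sum a_iu_i+\sum b_jv_j$. Every plan satisfies
\begin{equation}\label{eq:duality}
 \sum\sigma_{ij}c_{ij}=\val(u,v)+\sum\sigma_{ij}r_{ij}.
\end{equation}
Hence the \emph{gap} $\OPT(c)-\val(u,v)$ equals $\OPT(r)$.

If $A=\emptyset$, then $W_p(\alpha,\beta)^p=\OPT(c)$ for $c_{ij}=\norm{x_i-y_j}^p$. Otherwise we add a row $*$ with supply $|\beta|$ and a column $*$ with demand $|\alpha|$, and put
\[
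 c_{i*}=\dist(x_i,A)^p,\qquad c_{*j}=\dist(y_j,A)^p,\qquad c_{**}=0 .
\]
In a matching we may discard the pairs in $A\times A$, and replace any remaining point of $A$ by a point of $A$ nearest to its partner. Such matchings correspond to integer plans of the same cost, with $\sigma_{**}$ equal to the number of pairs having neither point in $A$. So again $W_p(\alpha,\beta)^p=\OPT(c)$.

\subsection{Model of computation}

The dimension, the norm, the set $A$ and the rational exponent $p\geq1$ are fixed, and constants may depend on them. The parameters $n,M,U,\eps,L$ are those of \eqref{eq:L}. We assume that $n\geq2$ and $M\geq1$, and we note that $L\geq\log n$. Logarithms are to base $2$. We count bit operations on a random access machine, and write
\[
 O^*(t)\quad\text{for}\quad t\cdot n^{o(1)}L^{O(1)} .
\]

Call a real number \emph{short} if it is algebraic of bounded degree and its minimal polynomial has integer coefficients with $O(L)$ bits. Short numbers can be compared, combined by a bounded number of arithmetic operations and root extractions, and rounded to multiples of a short rational, all in time $L^{O(1)}$ \cite{BPR}. The costs above are short.

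In Sections~\ref{sec:networks}--\ref{sec:euclid}, the sets $I$ and $J$ are arbitrary index sets with $N=|I|+|J|=O(n)$. All input numbers there are short, as are all edge lengths that we construct. A matrix is given by the data defining its entries and is never written out.

\subsection{Minimum cost flows}

\begin{theorem}[\cite{CKL,BNW}]\label{thm:flow}
Let $G$ be a directed acyclic graph with $m$ edges and nonnegative integer lengths at most $C$, where $C\geq 1$. Suppose that integer supplies and demands, of total at most $U$, admit a flow. In expected time $m^{1+o(1)}(\log 2CU)^{O(1)}$ one can compute an integer flow of minimum cost and an integer function $\pi$ on the vertices such that $\pi(w')-\pi(w)$ is at most the length of each edge $(w,w')$, with equality on the edges that carry flow.
\end{theorem}

The flow is given by \cite[Theorem 1.1]{CKL} with all capacities equal to $U+1$, which no flow in $G$ can reach. The algorithm of \cite{BNW}, run on the residual graph from an added source, returns either the distances $\pi$ or a negative cycle. In the latter case the flow computation has failed, and we repeat it.

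\subsection{Rectangles and polytopes}

A \emph{rectangle} in $I\times J$ is a set $I'\times J'$. Its \emph{size} is $|I'|+|J'|$, and the size of a family of rectangles is the sum of their sizes. The next lemma is the usual range tree construction.

\begin{lemma}\label{lem:dominance}
Fix $k$, and let $\xi_i,\zeta_j\in\R^k$ for $i\in I$ and $j\in J$. The set of pairs with $\xi_i\geq\zeta_j$ in every coordinate is the union of a family of rectangles of size $O^*(N)$, computable in time $O^*(N)$.
\end{lemma}

\begin{proof}
Sort $I\sqcup J$ by the first coordinate, putting elements of $J$ first in case of ties, and build a balanced binary tree on the sorted list. For each internal node, form the rectangle of rows in its right subtree and columns in its left subtree. These rectangles partition the pairs satisfying the first inequality, and have total size $O(N\log N)$. Repeat within each rectangle for the remaining coordinates.
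\end{proof}

\begin{lemma}[\cite{Cla}; see {\cite[Chapters 5 and 6]{Mat02}}]\label{lem:triangulation}
Fix $k$. A polytope in $\R^{k-1}$ defined by $s$ rational inequalities has a triangulation, using only its own vertices, with $O(s^{\lfloor(k-1)/2\rfloor})$ simplices. It can be computed in time polynomial in $s$ and the length of the coefficients.
\end{lemma}

One may take the bottom-vertex triangulation. It has at most as many maximal simplices as the polytope has flags, and the upper bound theorem bounds that number without any assumption of general position. The planar case of our main theorem uses only $k=4$, where the bound $O(s)$ follows from Euler's formula.

\section{Networks and the transportation problem}\label{sec:networks}

In this section we show that approximating slack matrices within a constant factor is enough to solve the transportation problem to high precision.

\subsection{Networks}

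\begin{definition}
Let $r$ be a nonnegative matrix on $I\times J$. A \emph{network} for $r$ with \emph{stretch} $K\geq1$ and \emph{error} $\eta\geq0$ is a directed acyclic graph $G$ with nonnegative edge lengths and with $I\sqcup J$ among its vertices, such that no edge enters $I$, no edge leaves $J$, and the shortest path distance satisfies
\[
 r_{ij}\leq d_G(i,j)\leq Kr_{ij}+\eta\qquad(i\in I,\ j\in J).
\]
Its \emph{size} is its number of edges. Its \emph{depth} is the largest number of edges on a directed path.
\end{definition}

\begin{lemma}\label{lem:operations}
\begin{enumerate}
\item If $r\leq r'\leq K'r+\eta'$, then a network for $r'$ with stretch $K$ and error $\eta$ is a network for $r$ with stretch $KK'$ and error $K\eta'+\eta$.
\item Suppose that $I\times J$ is covered by rectangles, and that on each of them $r$ has a network with stretch $K$ and error $\eta$. Their union, with the vertices outside $I\sqcup J$ kept disjoint, is a network for $r$ with stretch $K$ and error $\eta$.
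\item Suppose that $r'$ on $I\times S$ and $r''$ on $S\times J$ have networks with stretch $K$ and error $0$. Gluing them along $S$ gives a network for $\min_{s\in S}(r'_{is}+r''_{sj})$ with stretch $K$ and error $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement (1) is immediate. In (2), a path from $I$ to $J$ has no interior vertex in $I\sqcup J$, so it lies in one of the given networks. In (3), every path from $I$ to $J$ passes through exactly one vertex of $S$.
\end{proof}

A single entry $r_{ij}$ has a network consisting of one edge. When applying (2), we will use without comment that $\sum_tN_t^\gamma\leq(\sum_tN_t)^\gamma$ for $\gamma\geq1$.

\subsection{Improving the potentials}

\begin{theorem}\label{thm:boost}
Consider a transportation problem with $O(n)$ rows and columns, total supply at most $U$, and $0\leq c\leq C$ for a short positive integer $C$. Fix an integer $K\geq1$ and a number $\gamma\geq1$. Suppose that, given feasible short rational potentials and a short rational $\eta>0$, we can construct in expected time $O^*(n^\gamma)$ a network for the slack matrix with stretch $K$, error $\eta$, depth at most $6$ and size $O^*(n^\gamma)$.

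Then in expected time $O^*(n^\gamma)$ we can compute an integer plan $\sigma$ and feasible potentials with
\[
 \sum\sigma_{ij}c_{ij}\leq\val(u,v)+\eps .
\]
\end{theorem}

\begin{proof}
Let $\eta$ be the largest power of $2$ with $(2K+1)\eta U\leq\eps$. We maintain feasible potentials such that
\begin{equation}\label{eq:invariant}
 u_i,v_j\in\tfrac{\eta}{8K}\Z,\qquad -C\leq u_i\leq0\leq v_j\leq C .
\end{equation}
In particular they are short. We start with $u=v=0$, for which the gap is at most $CU$.

In each round, construct a network for the current slack matrix $r$ with error $\eta/4$, and round its lengths up to multiples of $\eta/8$. Since the depth is at most $6$, the result is a network $G$ with stretch $K$ and error $\eta$. By Theorem~\ref{thm:flow}, compute an integer minimum cost flow in $G$ from the supplies to the demands, together with a function $\pi$ with values in $\frac\eta8\Z$. Let $\omega$ be the cost of this flow. Then
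\begin{equation}\label{eq:pi}
 \pi(j)-\pi(i)\leq d_G(i,j),\qquad \omega=\sum b_j\pi(j)-\sum a_i\pi(i).
\end{equation}
Decomposing the flow into paths gives an integer plan $\sigma$ with $\sum\sigma_{ij}r_{ij}\leq\omega$. Conversely, an optimal plan for $r$ can be routed along shortest paths of $G$. Therefore
\begin{equation}\label{eq:omega}
 \gap\leq\sum\sigma_{ij}r_{ij}\leq\omega\leq K\gap+\,\eta U .
\end{equation}

Define new potentials by
\[
 u_i'=u_i-\frac{\pi(i)+\eta}{K},\qquad v_j'=v_j+\frac{\pi(j)}{K}.
\]
They are feasible, since by \eqref{eq:pi} their slack is at least $r_{ij}-(d_G(i,j)-\eta)/K\geq0$. Their value exceeds the old one by at least $(\omega-\eta U)/K$. By \eqref{eq:omega}, the new gap satisfies
\begin{equation}\label{eq:contraction}
 \gap'-\,\eta U\leq\Bigl(1-\frac1K\Bigr)(\gap-\,\eta U).
\end{equation}

We now restore \eqref{eq:invariant}. Subtract $\max_iu'_i$ from $u'$ and add it to $v'$. This changes neither the slack nor the value. Now $\max_i u'_i=0$, so feasibility gives $v'\leq C$. Replace each $v'_j$ by $\max(v'_j,0)$, and then each $u'_i$ by $\max(u'_i,-C)$. If either potential of a pair $(i,j)$ has changed, then their sum is at most $0\leq c_{ij}$. So the potentials remain feasible, and their value does not decrease.

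By \eqref{eq:contraction}, after $\lceil K\ln(C/\eta)\rceil=O(L)$ rounds the gap is at most $2\eta U$. Compute one more flow, and return its plan $\sigma$ together with the current potentials. By \eqref{eq:duality} and \eqref{eq:omega},
\[
 \sum\sigma_{ij}c_{ij}-\val(u,v)\leq(2K+1)\eta U\leq\eps .
\]
Each round takes expected time $O^*(n^\gamma)$. So does the path decomposition: each path has at most six edges, and subtracting as much flow as possible along it empties one of them.
\end{proof}

\section{Nonnegative matrices of low rank}\label{sec:rank}

Fix $k\geq4$, and put
\[
 m=\Bigl\lfloor\frac{k-1}{2}\Bigr\rfloor,\qquad \gamma_k=\frac{2m}{m+1}.
\]
Thus $\gamma_4=1$ and $\gamma_5=\gamma_6=4/3$. Throughout this section we are given vectors $\xi_i,\zeta_j\in\Q^k$, whose coordinates may have either sign, such that
\[
 r_{ij}=\ip{\xi_i}{\zeta_j}\geq0\qquad(i\in I,\ j\in J).
\]

\begin{theorem}\label{thm:rank}
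In expected time $O^*(N^{\gamma_k})$ we can construct a network for $r$ with stretch $4$, error $0$, depth $3$ and size $O^*(N^{\gamma_k})$.
\end{theorem}

We first treat matrices with a nonnegative factorization, and then cover $r$ by such matrices.

\subsection{Factored rectangles}

\begin{definition}
A rectangle $I'\times J'$ is \emph{factored} if we are given short vectors $\lambda_i,\mu_j\in\Q^k$ with nonnegative coordinates such that $r_{ij}=\ip{\lambda_i}{\mu_j}$ on $I'\times J'$.
\end{definition}

\begin{lemma}\label{lem:factored}
On a factored rectangle of size $N'$, the matrix $r$ has a network with stretch $4$, error $0$, depth $3$ and size $O^*(N')$, computable in time $O^*(N')$.
\end{lemma}

\begin{proof}
Round each nonzero coordinate of $\lambda_i$ and $\mu_j$ up to a power of $2$, and call the results $\hat\lambda_i$ and $\hat\mu_j$. Since all terms are nonnegative,
\[
 r_{ij}\leq\ip{\hat\lambda_i}{\hat\mu_j}\leq4r_{ij}.
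\]
A nonzero short rational has absolute value between $2^{-O(L)}$ and $2^{O(L)}$, so there are $O(L^k)$ distinct rounded vectors. Create a vertex for each distinct $\hat\lambda_i$ and, separately, a vertex for each distinct $\hat\mu_j$. Add edges $i\to\hat\lambda_i$ and $\hat\mu_j\to j$ of length $0$. For each pair of new vertices $\hat\lambda,\hat\mu$, add an edge $\hat\lambda\to\hat\mu$ of length $\ip{\hat\lambda}{\hat\mu}$. The unique path from $i$ to $j$ has length $\ip{\hat\lambda_i}{\hat\mu_j}$.
\end{proof}

\subsection{Covering by factored rectangles}

Put $\rho=2^{\lceil\sqrt{\log n}\,\rceil}$. Any fixed power of $\rho$ is $n^{o(1)}$.

\begin{lemma}\label{lem:cut}
In expected time $O^*(N)$ we can compute a partition $I=I_1\sqcup\dots\sqcup I_h$ and subsets $J_1,\dots,J_h\subset J$ such that
\[
 h=O\bigl((\rho\log n)^m\bigr),\qquad |I_t|\leq\lceil|I|/\rho^m\rceil,\qquad |J_t|\leq|J|/\rho,
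\]
together with a factorization of each rectangle $I_t\times(J\setminus J_t)$.
\end{lemma}

\begin{proof}
We may assume that $J\neq\emptyset$. We first ignore the bound on $|I_t|$. The rows with $\xi_i=0$ form one part, with $J_t=\emptyset$. Divide the other rows among the $2^k$ orthants and treat each orthant separately. Changing the sign of a coordinate in all of the vectors $\xi_i$ and $\zeta_j$ does not change $r$, so we may assume that every $\xi_i$ has nonnegative coordinates.

Let $\Sigma=\{z\in\R^k: z\geq0,\ \sum_lz_l=1\}$. Draw $s=\lceil C_0\rho\log n\rceil$ independent uniform elements of $J$, where $C_0$ is a large constant. Let $R$ be the set of elements drawn, and put
\[
 P=\{z\in\Sigma:\ip{z}{\zeta_j}\geq0\text{ for all }j\in R\}.
\]
Because $r\geq0$, every $\xi_i$ is a positive multiple of a point of $P$.

For $z\in\Sigma$, let $J(z)=\{j\in J:\ip{z}{\zeta_j}<0\}$. Each vertex of $P$ is the unique solution of $\sum_l z_l=1$ together with $k-1$ equations of the form $z_l=0$ or $\ip{z}{\zeta_j}=0$. It is therefore short, and it belongs to a set of at most $(|J|+k)^{k-1}$ points that does not depend on $R$. If such a point $z$ has $|J(z)|>|J|/(k\rho)$, then it lies in $P$ only if $R$ misses $J(z)$. This has probability at most $e^{-s/(k\rho)}$. For $C_0$ large, a union bound shows that with probability at least $1/2$,
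\begin{equation}\label{eq:conflict}
 |J(z)|\leq\frac{|J|}{k\rho}\qquad\text{for every vertex $z$ of $P$}.
\end{equation}
We compute the vertices, test \eqref{eq:conflict}, and draw a new sample if it fails.

By Lemma~\ref{lem:triangulation}, triangulate $P$ with $O(s^m)$ simplices. Assign each row $i$ to one simplex whose cone contains $\xi_i$. Consider a simplex with vertices $z^1,\dots,z^q$, where $q\leq k$. Let $I_t$ be the set of rows assigned to it, and let $J_t=J(z^1)\cup\dots\cup J(z^q)$. By \eqref{eq:conflict}, $|J_t|\leq|J|/\rho$. For $i\in I_t$, solve $\xi_i=\sum_l\lambda_{il}z^l$. The coefficients are nonnegative and short, and
\[
 r_{ij}=\sum_{l=1}^q\lambda_{il}\ip{z^l}{\zeta_j}.
\]
For $j\notin J_t$ all of the numbers $\ip{z^l}{\zeta_j}$ are nonnegative. After padding with zeros, this is a factorization of $I_t\times(J\setminus J_t)$.

Finally, split each $I_t$ into pieces of size at most $\lceil|I|/\rho^m\rceil$, keeping the same set $J_t$ for each piece. This adds at most $\rho^m$ parts. Testing every row and every column against every simplex takes time $N(sL)^{O(1)}=O^*(N)$.
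\end{proof}

\begin{proposition}\label{prop:cover}
In expected time $O^*(N^{\gamma_k})$ we can cover $I\times J$ by factored rectangles of total size $O^*(N^{\gamma_k})$.
\end{proposition}

\begin{proof}
We use recursion. A subproblem at level $t$ is a rectangle with at most
\[
 N_t=N\,(2/\rho^{m+1})^t
\]
rows and at most $N_t$ columns. Every subproblem uses the original vectors $\xi_i$ and $\zeta_j$, so the lengths of the numbers do not grow with $t$.

If $N_t\leq\rho^{m+1}$, output each entry of the subproblem as a factored rectangle. Otherwise apply Lemma~\ref{lem:cut} and output the factored rectangles that it gives. The uncovered pairs lie in $O((\rho\log n)^m)$ rectangles, each with at most $\lceil N_t/\rho^m\rceil$ rows and $N_t/\rho$ columns. To each of these apply Lemma~\ref{lem:cut} with the roles of rows and columns exchanged, and again output the factored rectangles. The pairs still uncovered lie in at most $(C_1\rho\log n)^{2m}$ rectangles, for a constant $C_1$. Each has at most $\lceil N_t/\rho^m\rceil/\rho\leq N_{t+1}$ rows and at most $\lceil N_t/\rho^{m+1}\rceil\leq N_{t+1}$ columns. These are the subproblems at level $t+1$.

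A subproblem at level $t$ contributes $O^*(N_t)$ to the output size and to the expected time. Hence level $t$ contributes
\begin{equation}\label{eq:level}
 O^*\bigl((C_1\rho\log n)^{2mt}N_t\bigr)=O^*\bigl(N\rho^{(m-1)t}\,2^t(C_1\log n)^{2mt}\bigr).
\end{equation}
Every level that occurs has $N_t\geq1$, that is, $\rho^{(m+1)t}\leq2^tN$. It follows that $t=O(\sqrt{\log n})$, and so $2^t(C_1\log n)^{2mt}=n^{o(1)}$. It also follows that $\rho^{(m-1)t}\leq2^tN^{(m-1)/(m+1)}$. Thus \eqref{eq:level} is $O^*(N^{2m/(m+1)})$, and the same bound holds for the sum over all levels.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Apply Lemma~\ref{lem:factored} to each rectangle given by Proposition~\ref{prop:cover}, and use Lemma~\ref{lem:operations}(2).
\end{proof}

\section{Nonnegative Monge matrices}\label{sec:monge}

A matrix $r$ with ordered rows and columns is \emph{Monge} if
\begin{equation}\label{eq:monge}
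 r_{ij}+r_{i'j'}\leq r_{ij'}+r_{i'j}\qquad\text{whenever $i\leq i'$ and $j\leq j'$}.
\end{equation}
Adding a constant to a row or to a column preserves this property.

\begin{proposition}\label{prop:monge}
Let $r$ be a nonnegative Monge matrix whose entries are short and can each be computed in time $L^{O(1)}$. Given a short rational $\eta>0$, in time $O^*(N)$ we can construct a network for $r$ with stretch $2$, error $\eta$, depth $2$ and size $O^*(N)$.
\end{proposition}

\begin{proof}
Let $m_j$ be the minimum of column $j$, and let $i(j)$ be the first row attaining it. If $j<j'$ and $i(j')<i(j)$, then $r_{i(j')j}>r_{i(j)j}$ and $r_{i(j)j'}\geq r_{i(j')j'}$, which contradicts \eqref{eq:monge}. So $i(j)$ is nondecreasing. We can therefore find all of the $i(j)$ from $O(N\log N)$ entries, by scanning the middle column and recursing on the two halves with restricted ranges of rows.

The matrix $r^0_{ij}=r_{ij}-m_j$ is nonnegative and Monge, and $r^0_{i(j)j}=0$. If $i\leq i(j)$ and $j\leq j'$, then \eqref{eq:monge} gives
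\[
 r^0_{ij}\leq r^0_{ij}+r^0_{i(j)j'}\leq r^0_{ij'}.
\]
Similarly, if $i\geq i(j)$ and $j'\leq j$, then $r^0_{ij}\leq r^0_{ij'}$. Thus row $i$ of $r^0$ is nonincreasing on the initial segment $\{j:i(j)<i\}$ and nondecreasing on the remaining columns. For each $\theta$, the set $\{j:r^0_{ij}\leq\theta\}$ is consequently a union of at most two intervals, which can be found by binary search.

Build a balanced binary tree on $J$. Create a vertex for each node of the tree, with an edge of length $m_j$ to each column $j$ below that node. Let $\theta$ run through $\eta,2\eta,4\eta,\dots$ until it exceeds a bound $2^{O(L)}$ for the entries of $r$. For each $i$ and each of these $O(L)$ values of $\theta$, write $\{j:r^0_{ij}\leq\theta\}$ as a union of $O(\log N)$ nodes, and join $i$ to each of them by an edge of length $\theta$. The distance from $i$ to $j$ is $m_j+\theta$, where $\theta$ is the least of our values with $\theta\geq r^0_{ij}$. This lies between $r_{ij}$ and $2r_{ij}+\eta$.
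\end{proof}

\section{Slack matrices of the Euclidean distance}\label{sec:euclid}

In this section $x_i,y_j\in\Q^d$, the potentials are rational, and
\begin{equation}\label{eq:euclid}
 r_{ij}=|x_i-y_j|-u_i-v_j\geq0 .
\end{equation}
Squaring relates $r$ to a matrix of rank $d+3$. In the plane this rank is five, which is one too many for an almost linear bound. We lower it to four by routing through points on a line.

\subsection{Points at comparable distances}

\begin{lemma}\label{lem:square}
Fix an integer $\Lambda\geq1$. Suppose that $\ell\leq|x_i-y_j|\leq\Lambda\ell$ for all $i$ and $j$, where $\ell>0$ is rational. Suppose also that all of the $x_i$, or all of the $y_j$, lie in a coordinate subspace of dimension $e\geq1$. Then in expected time $O^*(N^{\gamma_{e+3}})$ we can construct a network for $r$ with stretch $8\Lambda$, error $0$, depth $3$ and size $O^*(N^{\gamma_{e+3}})$.
\end{lemma}

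\begin{proof}
Write $D_{ij}=|x_i-y_j|$ and $w_{ij}=u_i+v_j$. By Lemma~\ref{lem:dominance}, we can cover $I\times J$ by rectangles of total size $O^*(N)$, on each of which either $w\geq0$ or $w\leq0$.

On a rectangle with $w\geq0$ we have $0\leq w\leq D$, so $\ell\leq D+w\leq2\Lambda\ell$. Since $D^2-w^2=r\,(D+w)$ entrywise,
\[
 r\leq\frac{D^2-w^2}{\ell}\leq2\Lambda r .
\]
Moreover,
\[
 D_{ij}^2-w_{ij}^2=(|x_i|^2-u_i^2)+(|y_j|^2-v_j^2)-2u_iv_j-2\ip{x_i}{y_j}.
\]
Only $e$ coordinates contribute to the last term, so the right side is an inner product of explicit vectors in $\Q^{e+3}$.

On a rectangle with $w\leq0$ we have $r\leq\Lambda\ell-w\leq\Lambda r$, and $\Lambda\ell-u_i-v_j$ is an inner product of vectors in $\Q^2\subset\Q^{e+3}$.

In both cases we apply Theorem~\ref{thm:rank}, and then use parts (1) and (2) of Lemma~\ref{lem:operations}.
\end{proof}

\subsection{Portals in the plane}

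\begin{lemma}\label{lem:portals}
Suppose that the $x_i$ are distinct points of $[-\frac52,-\frac12]\times[0,4]$ and that the $y_j$ are distinct points of $[\frac12,\frac52]\times[0,4]$. Given a short rational $\eta>0$, in expected time $O^*(N)$ we can construct a network for $r$ with constant stretch, error $\eta$, depth $6$ and size $O^*(N)$.
\end{lemma}

\begin{proof}
For $s\in[0,4]$, write $\bar s=(0,s)$, and put
\[
 f_i(s)=u_i-|x_i-\bar s|,\qquad g_j(s)=|y_j-\bar s|-v_j,\qquad \Phi_{ij}=g_j-f_i .
\]
By the triangle inequality, $\Phi_{ij}\geq r_{ij}$. Equality holds at the height $s_{ij}\in[0,4]$ at which the segment from $x_i$ to $y_j$ crosses the vertical axis, and $\Phi_{ij}'(s_{ij})=0$. Let $f=\max_if_i$ and $g=\min_jg_j$. Since $r\geq0$, we have $f\leq g$.

If $x$ is any one of our points and $\tau$ is its first coordinate, then $\frac12\leq|x-\bar s|\leq5$. The second derivative of $s\mapsto|x-\bar s|$ is $\tau^2/|x-\bar s|^3$, which lies in $[\frac1{500},2]$. Hence
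\begin{equation}\label{eq:curvature}
 \tfrac1{250}\leq\Phi_{ij}''\leq4\qquad\text{on }[0,4].
\end{equation}

\emph{The envelopes.} Let $i\neq i'$. The points $x_i$ and $x_{i'}$ lie on the same side of the axis, so $f_i'(s)=f_{i'}'(s)$ only if $\bar s$ lies on the line through them. This happens for at most one $s$, and hence $f_i-f_{i'}$ has at most two zeros. Squaring twice shows that these zeros are roots of a nonzero polynomial of degree at most two with short rational coefficients. The same holds for the $g_j$. The envelopes $f$ and $g$ therefore have $O(N)$ pieces, and divide and conquer computes them with $O(N\log N)$ operations on short numbers \cite[Chapters 1 and 6]{SAbook}. Overlaying them, we cover $[0,4]$ by $O(N)$ closed intervals $T$, on each of which $g-f$ equals a single function $\Phi_{i_0j_0}$. Let $s_T$ be the point of $T$ nearest to $s_{i_0j_0}$. It minimizes $g-f$ on $T$.

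\emph{The portals.} Let $\delta\leq1$ be a power of $2$, to be chosen below. For each $T$, round $s_T$ down to a multiple $\tilde s_T$ of $\delta$. Let $S\subset[0,4]$ be the set of these $O(N)$ numbers. We claim that
\begin{equation}\label{eq:portal}
 r_{ij}\leq\min_{s\in S}\Phi_{ij}(s)\leq2001\,r_{ij}+4\delta^2 .
\end{equation}
The first inequality was noted above. For the second, choose $T$ containing $s_{ij}$. The function $g-f$ is nonnegative, has second derivative at least $\frac1{250}$ on $T$, and is minimized on $T$ at $s_T$. Therefore
\[
 \tfrac1{500}(s_{ij}-s_T)^2\leq(g-f)(s_{ij})-(g-f)(s_T)\leq\Phi_{ij}(s_{ij})=r_{ij}.
\]
It follows that $(s_{ij}-\tilde s_T)^2\leq1000\,r_{ij}+2\delta^2$. By \eqref{eq:curvature} and $\Phi'_{ij}(s_{ij})=0$, we have $\Phi_{ij}(\tilde s_T)\leq r_{ij}+2(s_{ij}-\tilde s_T)^2$. This proves \eqref{eq:portal}.

\emph{The network.} For each $s\in S$, evaluate the envelope and choose a short rational $z_s$ with $f(s)\leq z_s\leq f(s)+\delta^2$. Define
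\begin{align*}
 r'_{is}&=z_s-f_i(s)=|x_i-\bar s|-u_i+z_s,\\
 r''_{sj}&=g_j(s)-z_s+\delta^2=|\bar s-y_j|-(z_s-\delta^2)-v_j .
\end{align*}
Both matrices are nonnegative, the second because $f\leq g$. Both have the form \eqref{eq:euclid}, with distances in $[\frac12,5]$ and with one of the two point sets on a coordinate axis. Lemma~\ref{lem:square}, with $e=1$, $\ell=\frac12$ and $\Lambda=10$, gives networks for them with stretch $80$, error $0$ and size $O^*(N)$.

Glue these networks along $S$. Since $r'_{is}+r''_{sj}=\Phi_{ij}(s)+\delta^2$, Lemma~\ref{lem:operations} and \eqref{eq:portal} show that the result is a network for $r$ with stretch $80\cdot2001$ and error $400\delta^2$. Take $\delta$ to be the largest power of $2$ with $\delta\leq1$ and $400\delta^2\leq\eta$.
\end{proof}

\subsection{Arbitrary point sets}

\begin{proposition}\label{prop:euclid}
Suppose that the $x_i$ are distinct, that the $y_j$ are distinct, and that all of them lie in $\Z^d\cap[-M,M]^d$. Put $\gamma=1$ if $d=2$ and $\gamma=\gamma_{d+3}$ if $d\geq3$. Given a short rational $\eta>0$, in expected time $O^*(N^\gamma)$ we can construct a network for $r$ with constant stretch, error $\eta$, depth at most $6$ and size $O^*(N^\gamma)$.
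\end{proposition}

\begin{proof}
There are at most $N$ pairs with $x_i=y_j$, and we give each of them its own edge. For $\ell=\frac12,1,2,4,\dots$, consider the grid of cubes $\ell(\kappa+[0,1)^d)$ with $\kappa\in\Z^d$. Call $\norm{\kappa-\kappa'}_\infty$ the \emph{offset} of two cubes of the same grid. Distinct integer points lie in cubes with offset at least $2$ when $\ell=\frac12$. Our points lie in cubes with offset at most $1$ when $\ell>M$. At the largest $\ell$ for which the offset is at least $2$, it is at most $3$, since the parent cubes have offset at most $1$.

For each $\ell\leq M$ and each ordered pair of cubes with offset $2$ or $3$, form the rectangle of rows in the first cube and columns in the second, provided that both sets are nonempty. These rectangles cover all pairs with $x_i\neq y_j$. Each point belongs to $O(1)$ of them for each $\ell$, so their total size is $O(NL)$, and they can be found by sorting.

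On such a rectangle, $\ell\leq|x_i-y_j|\leq4d\ell$. If $d\geq3$, apply Lemma~\ref{lem:square} with $e=d$. If $d=2$, divide the points and the potentials by $\ell$. After a translation and a symmetry of the square, the two cubes lie in the two boxes of Lemma~\ref{lem:portals}. Apply that lemma with error $\eta/\ell$, and multiply the lengths by $\ell$. In both cases Lemma~\ref{lem:operations}(2) completes the proof.
\end{proof}

\section{Computing Wasserstein distances}\label{sec:main}

\subsection{Persistence diagrams on metric pairs}

We can now prove the main result. Theorem~\ref{thm:intro} is contained in the case $d=2$.

\begin{theorem}\label{thm:main}
Let $(X,A)$ be as in Section~\ref{sec:background}, and define $\gamma$ as follows.
\begin{enumerate}[(a)]
\item If the norm is polyhedral and $p\geq1$ is rational, let $\gamma=1$.
\item If the norm is Euclidean and $p=2$, let $\gamma=2-2/(\lceil d/2\rceil+1)$.
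\item If the norm is Euclidean and $p=1$, let $\gamma=1$ for $d=2$, and let $\gamma=2-2/(\lfloor d/2\rfloor+2)$ for $d\geq3$.
\end{enumerate}
In expected time $n^{\gamma+o(1)}L^{O(1)}$ we can compute a matching between $\alpha$ and $\beta$, of some cost $\omega$, and feasible rational potentials $(u,v)$ such that
\[
 \val(u,v)\leq W_p(\alpha,\beta)^p\leq\omega\leq\val(u,v)+\eps .
\]
In case \textup{(b)}, and in case \textup{(a)} with $p$ an integer, we can compute an optimal matching in expected time $n^{\gamma+o(1)}(\log2MU)^{O(1)}$.
\end{theorem}

\begin{proof}
We apply Theorem~\ref{thm:boost} to the transportation problem of Section~\ref{sec:transport}, whose costs are $O(M^p)$. Let $(u,v)$ be feasible short rational potentials with slack matrix $r$. Each of the $O(n)$ entries in the row $*$ or the column $*$ receives its own edge. By Lemma~\ref{lem:operations}(2), it remains to construct a network on $I\times J$.

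(a) For $e\in E$, we have $\norm{x_i-y_j}=\ip{e}{x_i-y_j}$ if and only if
\[
 \ip{e-e'}{x_i}\geq\ip{e-e'}{y_j}\qquad\text{for all }e'\in E .
\]
By Lemma~\ref{lem:dominance}, we can therefore cover $I\times J$ by rectangles of total size $O^*(n)$, on each of which a single $e$ attains the norm. On such a rectangle,
\[
 c_{ij}=(s_i-t_j)^p,\qquad\text{where }s_i=\ip{e}{x_i}\geq t_j=\ip{e}{y_j}.
\]
Order the rows by $s_i$ and the columns by $t_j$. For $i\leq i'$ and $j\leq j'$, the numbers $s_i-t_j$ and $s_{i'}-t_{j'}$ lie between $s_i-t_{j'}$ and $s_{i'}-t_j$, and the two pairs have the same sum. Since $t\mapsto t^p$ is convex on $[0,\infty)$, the matrix $c$ is Monge on this rectangle, and hence so is $r$. Apply Proposition~\ref{prop:monge}.

(b) We have $r_{ij}=\ip{\xi_i}{\zeta_j}$ for the vectors
\[
 \xi_i=(1,\ x_i,\ |x_i|^2-u_i),\qquad \zeta_j=(|y_j|^2-v_j,\ -2y_j,\ 1)
\]
in $\Q^{d+2}$. Apply Theorem~\ref{thm:rank}, noting that $\gamma_{d+2}=2-2/(\lceil d/2\rceil+1)$.

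(c) Apply Proposition~\ref{prop:euclid}, noting that $\gamma_{d+3}=2-2/(\lfloor d/2\rfloor+2)$.

This proves the first assertion. For the second, the distance to a rational polyhedron in a polyhedral norm is the maximum of finitely many rational affine functions, by linear programming duality. The squared Euclidean distance to a rational polyhedron equals, at each point, the squared distance to the affine hull of one of its faces, and this is a rational polynomial from a finite list. So in the stated cases all costs lie in $q^{-1}\Z$ for a constant integer $q\geq1$. Take $\eps=1/(2q)$. The cost of our integer plan and the optimal cost both lie in $q^{-1}\Z$, and they differ by less than $1/q$. Hence they are equal.
\end{proof}

To approximate the distance $W_p$ itself to within $\eps$, use the theorem with $\eps^{\lceil p\rceil}$ in place of $\eps$. This changes $L$ by at most a constant factor.

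\subsection{Virtual persistence diagrams and the Wasserstein norm}

\begin{corollary}\label{cor:norm}
Let $A\neq\emptyset$, and suppose that $X$ is the Euclidean plane or that its norm is polyhedral. Let $\mu\in V(X,A)$ be supported on $n$ points of $\Z^d\cap[-M,M]^d$, with integer coefficients whose absolute values sum to $U$. In expected time $n^{1+o(1)}L^{O(1)}$ we can compute $\norm{\mu}_{W_1}$ to within $\eps$, together with a formula with $O(n)$ terms for a $1$-Lipschitz function $h$ that vanishes on $A$ and satisfies
\[
 \int h\,d\mu\geq\norm{\mu}_{W_1}-\eps .
\]
In particular, the same bound holds for the distance $W_1$ between virtual persistence diagrams.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} with $p=1$, $\alpha=\mu^+$ and $\beta=\mu^-$. Then $\norm{\mu}_{W_1}-\eps\leq\val(u,v)\leq\norm{\mu}_{W_1}$. Define the $1$-Lipschitz function
\[
 h(x)=\min\Bigl\{\dist(x,A),\ \min_{j\in J}\bigl(\norm{x-y_j}-v_j-u_*\bigr)\Bigr\}.
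\]
Since $u_*+v_j\leq\dist(y_j,A)$, it vanishes on $A$. The inequalities $u_i+v_*\leq\dist(x_i,A)$, $u_i+v_j\leq\norm{x_i-y_j}$ and $u_*+v_*\leq0$ give $h(x_i)\geq u_i+v_*$. Also $h(y_j)\leq-v_j-u_*$. Therefore
\[
 \int h\,d\mu\geq\sum_{i\in I}a_i(u_i+v_*)+\sum_{j\in J}b_j(v_j+u_*)=\val(u,v),
\]
where the last equality holds because the row $*$ has supply $|\beta|$ and the column $*$ has demand $|\alpha|$.
\end{proof}

\end{document}
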